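# Comparing Swendsen–Wang and Glauber Dynamics at All Temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** A step of the Swendsen–Wang dynamics can change all $n$ spins of a Potts configuration, whereas a step of the Glauber dynamics changes one. The former is expected to be worth $n$ steps of the latter, but Ullrich's general comparison theorem credits it with only one. We supply the missing factor. For every ferromagnetic Potts model, the Swendsen–Wang spectral gap is at least $ne^{-B}/47$ times the Glauber spectral gap, where $B$ is the largest total coupling at a vertex. The graph, the temperature, the number of colours, the external fields and the boundary condition are arbitrary. With the same constant, a log-Sobolev inequality for the Glauber dynamics implies entropy contraction for Swendsen–Wang. We show that the dependence on $n$, on $B$ and on the Glauber gap is optimal. The proof applies to general Edwards–Sokal auxiliary variable algorithms, including hit and run for weighted permutations.

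*Keywords:* auxiliary variables, log-Sobolev inequality, Markov chain Monte Carlo, Potts model, spectral gap

## 1 Introduction

Sampling from a Gibbs distribution is a basic task in statistics and statistical physics. The simplest method is the Glauber dynamics, which resamples one randomly chosen coordinate at a time. Swendsen and Wang (1987) proposed a global alternative for the ferromagnetic Potts model. It draws random bonds between agreeing neighbours and then recolours all the resulting clusters. Edwards and Sokal (1988) extended the construction to general distributions, and Andersen and Diaconis (2007) survey its use in statistics.

A long-standing problem is to show that the global algorithm is not slower than the local one for equal work. Since one Swendsen–Wang step visits all $n$ vertices, it should be compared with a *sweep* of $n$ Glauber steps. Ullrich (2013) proved that on a graph of maximum degree $\Delta$, with $q$ colours and coupling $\beta$,
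$$\operatorname{gap}(P_{SW})\ \ge\ (qe^{2\beta})^{-O(\Delta)}\operatorname{gap}(P_G),$$
and remarked that a factor of $n$ is probably missing. As $\operatorname{gap}(P_G)\le 1/n$, this inequality never gives a relaxation time below order $n$.

Later works obtained optimal bounds under structural hypotheses. Blanca, Caputo, Sinclair and Vigoda (2019) proved a constant gap on $\mathbb Z^d$ under strong spatial mixing, and Blanca et al. (2022a) proved $O(\log n)$ mixing in that setting. Blanca et al. (2022b) treated bounded-degree graphs under spectral independence. Blanca and Zhang (2023) allowed growing degrees, and a recent preprint (arXiv:2612.46366) gives degree-free bounds, again under spectral independence. These hypotheses concern a whole family of conditional distributions, and they can fail at critical points and at low temperatures. Blanca et al. (2023) dealt with fixed boundary conditions on trees, using the tree structure.

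Here we prove the comparison itself, with none of these hypotheses:
$$\operatorname{gap}(P_{SW})\ \ge\ \frac{e^{-B}}{47}\; n\,\operatorname{gap}(P_G). \tag{1}$$
The parameter $B$ is the largest total coupling at a vertex, so $B=\beta\Delta$ when the couplings are equal. Thus (1) gains the factor $n$, does not involve $q$, and involves the degree only through $B$. We also prove its entropy counterpart. To our knowledge, neither inequality was previously available.

The proof raises the intensity of the bonds above the value used by the algorithm and measures how much more they reveal about the spins. Interpolation along a noise process is familiar from the analysis of the proximal sampler (Chen et al., 2022) and from localization schemes (Chen and Eldan, 2022). We combine it with the Poisson inequality of Wu (2000). We also use the observation that a vertex without bonds is free to change colour, as did Ullrich (2013) and Blanca et al. (2019). The new step is a functional inequality for the marginal law of the bonds. It needs the Glauber inequality for the target distribution only, and for none of its conditionals.

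Section 2 defines the chains in a general setting. Section 3 studies the effect of the bond intensity, and Section 4 derives the general comparison. Section 5 proves (1) and shows that it is sharp. Section 6 gives further applications, and Section 7 discusses what remains open.

## 2 Preliminaries

Let $\mu$ be a positive probability distribution on a finite set $\Omega$ with $|\Omega|\ge2$, and let $X\sim\mu$. Write $\operatorname{Ent}f=\mathbb E[f\log f]-\mathbb Ef\log \mathbb Ef$. A *local chain* is given by rates $c(x,y)\ge0$, $x\ne y$, with $\mu(x)c(x,y)=\mu(y)c(y,x)$. Its Dirichlet form is
$$\mathcal E(g)=\frac12\sum_{x,y}\mu(x)c(x,y)\{g(x)-g(y)\}^2 .$$
Its spectral gap $\gamma$ and log-Sobolev constant $\alpha$ are the largest numbers such that
$$\gamma\operatorname{Var}f\le\mathcal E(f),\qquad \alpha\operatorname{Ent}f\le\mathcal E(\sqrt f), \tag{2}$$
for all real $f$ and all $f\ge0$, respectively. We assume that the chain is irreducible, since otherwise our bounds are vacuous. Then $0<2\alpha\le\gamma$ (Diaconis and Saloff-Coste, 1996).

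Suppose that $\Omega$ is a subset of a product space with $n$ coordinates. The Glauber dynamics $P_G$ picks a uniform coordinate $v$ and resamples it from $\mu(\cdot\mid X_{-v})$. The corresponding local chain updates each coordinate at rate one. For this chain,
$$\mathcal E(g)=\sum_v\mathbb E\operatorname{Var}(g\mid X_{-v}),\qquad \gamma=n\operatorname{gap}(P_G).$$
Testing (2) on a non-constant function of one coordinate gives $\gamma\le1$, and hence also $\alpha\le 1$.

**Definition 1** (bond system). A bond system consists of a finite set $\mathcal B$ of bonds, weights $\beta_e>0$ for $e\in\mathcal B$, and a set $A(x)\subseteq\mathcal B$ of *satisfied* bonds for every $x\in\Omega$. We write $\beta(S)=\sum_{e\in S}\beta_e$.

Each bond system defines a Markov chain $P$ on $\Omega$, which we call its cluster chain.

> **Algorithm 1: One Step of the Cluster Chain**
>
> **Input:** the current state $x$.
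> 1. Keep each $e\in A(x)$ independently with probability $1-e^{-\beta_e}$. Let $\omega$ be the set of kept bonds.
> 2. Draw $y$ with probability proportional to $\mu(y)e^{-\beta(A(y))}\mathbb 1\{\omega\subseteq A(y)\}$.
>
> **Output:** the new state $y$.

The main example is the ferromagnetic Potts model on a graph with $n$ vertices,
$$\mu(x)\ \propto\ \prod_v\nu_v(x_v)\,\exp\Big(\sum_{uv}\beta_{uv}\mathbb 1\{x_u=x_v\}\Big),\qquad x\in\{1,\dots,q\}^n . \tag{3}$$
The functions $\nu_v\ge0$ encode external fields and boundary conditions, and $\Omega$ is the support of $\mu$. Take the edges as bonds and let $A(x)$ be the set of monochromatic edges. Step 2 then gives each connected component $C$ of $\omega$, independently, the colour $a$ with probability proportional to $\prod_{v\in C}\nu_v(a)$. This is the Swendsen–Wang dynamics $P_{SW}$.

For a reversible chain $P$, let $\operatorname{gap}(P)$ be one minus its second largest eigenvalue. Let $\delta(P)$ be the largest number such that $\operatorname{Ent}(Pf)\le\{1-\delta(P)\}\operatorname{Ent}f$ for all $f\ge0$. By Pinsker's inequality, the time to reach total variation distance $1/4$ from the worst starting state satisfies
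$$t_{mix}(P)\le\big\lceil\delta(P)^{-1}\log\{8\log(1/\mu_{\min})\}\big\rceil . \tag{4}$$

We treat variance and entropy together. Let $\Phi(u)$ be either $u^2$ or $u\log u$, and set
$$\operatorname{Ent}_\Phi Z=\mathbb E\Phi(Z)-\Phi(\mathbb EZ),\qquad D(a\mid b)=\Phi(a)-\Phi(b)-\Phi'(b)(a-b).$$
In the variance case $D(a\mid b)=(a-b)^2$. In the entropy case we take all functions to be strictly positive, which suffices by continuity. Since $\log(a/b)\ge2(1-\sqrt{b/a})$, in that case
$$D(a\mid b)=a\log(a/b)-a+b\ \ge\ (\sqrt a-\sqrt b)^2 . \tag{5}$$
In both cases $D$ is jointly convex.

## 3 Varying the Bond Intensity

### 3.1 The Information Carried by the Bonds

For $S\subseteq\mathcal B$ and $s\ge0$, let $\xi_s^S$ be the random subset of $S$ that contains each $e$ independently with probability $1-e^{-s\beta_e}$. We abbreviate $\omega\cup\{e\}$ to $\omega+e$. Differentiating the product law gives, for any function $g$,
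$$\frac{d}{ds}\mathbb Eg(\xi_s^S)=\sum_{e\in S}\beta_e\,\mathbb E\{g(\xi_s^S+e)-g(\xi_s^S)\}. \tag{6}$$

For $s>0$, let $\omega_s$ have the law of $\xi_s^{A(x)}$ conditionally on $X=x$. Then
$$\mathbb P(\omega_s=\omega\mid X=x)=\mathbb 1\{\omega\subseteq A(x)\}\,e^{-s\beta(A(x))}\prod_{e\in\omega}(e^{s\beta_e}-1).$$
The last product does not depend on $x$, so it cancels from the conditional law:
$$\mathbb P(X=x\mid\omega_s=\omega)\ \propto\ \mu(x)e^{-s\beta(A(x))}\mathbb 1\{\omega\subseteq A(x)\}. \tag{7}$$
Algorithm 1 therefore draws $\omega_1$ given $X$, and then $X$ given $\omega_1$. It follows that $P$ is reversible for $\mu$ and positive semidefinite.

Fix a function $f$ on $\Omega$ and define
$$h_s(\omega)=\mathbb E\{f(X)\mid\omega_s=\omega\},\qquad V(s)=\operatorname{Ent}_\Phi h_s(\omega_s).$$
The function $h_s$ is defined on every $\omega$ contained in some $A(x)$, and it is smooth in $s$. By Jensen's inequality, $V(s)\le\operatorname{Ent}_\Phi f$. Since $Pf(x)=\mathbb E\{h_1(\omega_1)\mid X=x\}$, we have
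$$\operatorname{Cov}(f,Pf)=V(1)\ \ \text{(variance case)},\qquad \operatorname{Ent}(Pf)\le V(1)\ \ \text{(entropy case)}. \tag{8}$$
So it is enough to show that $V(s)$ grows by a definite factor as $s$ increases beyond $1$.

For $e\in A(x)$, put
$$I_s(x,e)=\beta_e\,\mathbb E\big\{D\big(h_s(\omega_s+e)\mid h_s(\omega_s)\big)\,\big|\,X=x\big\},\qquad I(s)=\sum_x\mu(x)\sum_{e\in A(x)}I_s(x,e).$$
The following is a de Bruijn identity, of the type known for Poisson channels (Guo et al., 2008).

**Claim 1.** *For every $s>0$, $V'(s)=I(s)$.*

*Proof.* We have $\operatorname{Ent}_\Phi f-V(s)=\mathbb E\,D(f(X)\mid h_s(\omega_s))$. This is a finite sum, which depends on $s$ through $h_s$ and through the law of $\omega_s$. The first dependence contributes
$$-\mathbb E\big[\Phi''(h_s(\omega_s))\,\partial_sh_s(\omega_s)\,\{f(X)-h_s(\omega_s)\}\big]$$
to the derivative, and this vanishes on conditioning on $\omega_s$. Applying (6) to the second gives
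$$-V'(s)=\sum_e\beta_e\,\mathbb E\Big[\mathbb 1\{e\in A(X)\}\big\{D(f(X)\mid h_s(\omega_s+e))-D(f(X)\mid h_s(\omega_s))\big\}\Big].$$
Fix $e$ and $\omega$ for which the event $\{\omega_s=\omega,\ e\in A(X)\}$ has positive probability, and condition on this event. By (7), the conditional law of $X$ equals its law given $\omega_s=\omega+e$. The conditional mean of $f(X)$ is therefore $a=h_s(\omega+e)$.

The difference in braces is an affine function of $f(X)$, because the terms $\Phi(f(X))$ cancel. Its conditional mean is thus $D(a\mid a)-D(a\mid h_s(\omega))=-D(a\mid h_s(\omega))$. Summing over $\omega$ and $e$ gives $-V'(s)=-I(s)$. ∎

### 3.2 Two Inequalities for Independent Bonds

In this subsection $S$ is fixed and $\xi_s=\xi_s^S$. The first inequality is the Poisson Poincaré inequality in the variance case, and is due to Wu (2000) in the entropy case. A short proof is given in the Supplementary Materials.

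**Claim 2.** *For every function $g$ on the subsets of $S$,*
$$\operatorname{Ent}_\Phi g(\xi_s)\le s\sum_{e\in S}\beta_e\,\mathbb E\,D\big(g(\xi_s+e)\mid g(\xi_s)\big).$$

The second inequality bounds the effect of deleting all the bonds in $S$. Its constant depends on their total weight and not on their number, which is why the degree does not appear in (1). Define
$$\psi_s(b)=s+\frac{4(e^{sb/2}-1)^2}{b},\qquad \psi_s(0)=s .$$
This function is increasing in both $s$ and $b$.

**Lemma 3.1.** *For every real function $g$ on the subsets of $S$,*
$$\mathbb E\{g(\xi_s)-g(\emptyset)\}^2\le\psi_s(\beta(S))\sum_{e\in S}\beta_e\,\mathbb E\{g(\xi_s+e)-g(\xi_s)\}^2 .$$

*Proof.* Assume that $b=\beta(S)>0$, and write $J_t=\sum_{e\in S}\beta_e\mathbb E\{g(\xi_t+e)-g(\xi_t)\}^2$. Let $t\le s$, and consider the likelihood ratio of $\xi_t$ with respect to $\xi_s$. A present bond contributes a factor of at most $1$, and an absent bond $e$ contributes $e^{(s-t)\beta_e}$. Hence $J_t\le e^{(s-t)b}J_s$. By (6) and the Cauchy–Schwarz inequality,
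$$|\mathbb Eg(\xi_s)-g(\emptyset)|\le\int_0^s\sqrt{bJ_t}\,dt\le\sqrt{bJ_s}\int_0^se^{(s-t)b/2}\,dt=\frac{2(e^{sb/2}-1)}{\sqrt b}\sqrt{J_s}.$$
Claim 2 gives $\operatorname{Var}g(\xi_s)\le sJ_s$. Adding the variance to the squared bias proves the lemma. ∎

## 4 The Comparison Inequality

### 4.1 General Bond Systems

Two parameters relate a local chain to a bond system. Let $B$ and $r$ be numbers such that
$$\beta(A(x)\setminus A(y))\le B\quad\text{whenever } c(x,y)>0, \tag{9}$$
$$\sum_yc(x,y)\mathbb 1\{e\notin A(y)\}\le r\quad\text{for all } x \text{ and all } e\in A(x). \tag{10}$$
In words, a local move breaks bonds of total weight at most $B$, and any given bond is broken at rate at most $r$. Put $\lambda=\gamma$ in the variance case and $\lambda=\alpha$ in the entropy case.

**Lemma 4.1.** *For every $s>0$,*
$$V(s)\le\Big\{s+\frac{2r\,\psi_s(B)}{\lambda}\Big\}I(s).$$

*Proof.* Write $h=h_s$ and $H(x)=\mathbb Eh(\xi_s^{A(x)})$. Conditioning on $X$ gives
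$$V(s)=\sum_x\mu(x)\operatorname{Ent}_\Phi h(\xi_s^{A(x)})+\operatorname{Ent}_\Phi H(X). \tag{11}$$
The first term is at most $sI(s)$, by Claim 2 with $S=A(x)$.

For the second term, let $\hat u=u$ in the variance case and $\hat u=\sqrt u$ in the entropy case. By (2),
$$\operatorname{Ent}_\Phi H(X)\le\mathcal E(\hat H)/\lambda .$$
Fix $x,y$ with $c(x,y)>0$. Let $\eta=\xi_s^{A(x)\cap A(y)}$ and $\xi=\xi_s^{A(x)\setminus A(y)}$ be independent, so that $H(x)=\mathbb Eh(\eta\cup\xi)$. Define $H_{xy}=\mathbb Eh(\eta)$, which is symmetric in $x$ and $y$. Then
$$\{\hat H(x)-\hat H_{xy}\}^2\le\mathbb E\{\hat h(\eta\cup\xi)-\hat h(\eta)\}^2 .$$
This is Jensen's inequality in the variance case, and the triangle inequality in $L^2$ in the entropy case.

Condition on $\eta$ and apply Lemma 3.1 to $g=\hat h(\eta\cup\cdot)$ with $S=A(x)\setminus A(y)$. Using (9), and (5) in the entropy case, we obtain
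$$\{\hat H(x)-\hat H_{xy}\}^2\le\psi_s(B)\sum_{e\in A(x)\setminus A(y)}I_s(x,e).$$
Now $\{\hat H(x)-\hat H(y)\}^2\le2\{\hat H(x)-\hat H_{xy}\}^2+2\{\hat H(y)-\hat H_{xy}\}^2$. By reversibility, the two terms contribute equally to the Dirichlet form. Therefore
$$\begin{aligned}
\mathcal E(\hat H)&\le2\sum_{x,y}\mu(x)c(x,y)\{\hat H(x)-\hat H_{xy}\}^2\\
&\le2\psi_s(B)\sum_x\mu(x)\sum_{e\in A(x)}I_s(x,e)\sum_yc(x,y)\mathbb 1\{e\notin A(y)\}\\
&\le2r\,\psi_s(B)\,I(s),
\end{aligned}$$
where the last step uses (10). Substituting in (11) completes the proof. ∎

**Theorem 1.** *Let $P$ be the cluster chain of a bond system, and let a local chain satisfy (9) and (10). Then*
$$\frac1{\operatorname{gap}(P)}\le3+2B+\frac{22\,re^B}{\gamma},\qquad \frac1{\delta(P)}\le3+2B+\frac{22\,re^B}{\alpha}.$$

*Proof.* Let $\ell=1/\max(1,B)$ and $1\le s\le1+\ell$. We first check that $\psi_s(B)\le4\ell e^{B+1}$. If $B\ge1$, then $sB\le B+1$. Since $8e^{sB/2}\ge8+4sB$,
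$$B\psi_s(B)=sB+4e^{sB}-8e^{sB/2}+4\le4e^{B+1}.$$
If $B<1$, then $s\le2$ and $e^B-1\le(e-1)B$. Hence $\psi_s(B)\le2+4(e-1)(e^B-1)\le4e^{B+1}$.

Claim 1 and Lemma 4.1 now give $V'(s)\ge V(s)/K$ on $[1,1+\ell]$, where $K=2+8r\ell e^{B+1}/\lambda$. Integrating,
$$V(1)\le e^{-\ell/K}V(1+\ell)\le e^{-\ell/K}\operatorname{Ent}_\Phi f .$$
This holds for every $f$. By (8), $1-e^{-\ell/K}$ is a lower bound for $\operatorname{gap}(P)$ in the variance case and for $\delta(P)$ in the entropy case. Finally,
$$\frac1{1-e^{-\ell/K}}\le1+\frac K\ell=1+2\max(1,B)+\frac{8e\cdot re^B}{\lambda},$$
and $8e<22$. ∎

### 4.2 Spin Systems

**Corollary 1.** *Let $\Omega$ be a subset of a product space with $n$ coordinates, and let $\alpha$ be the log-Sobolev constant of the rate-one Glauber dynamics. Suppose that each event $\{e\in A(x)\}$ depends on at most $k\ge1$ coordinates, and that changing one coordinate breaks bonds of total weight at most $B$. Then*
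$$\operatorname{gap}(P)\ge\frac{e^{-B}}{3+22k}\,n\operatorname{gap}(P_G),\qquad\delta(P)\ge\frac{e^{-B}}{3+22k}\,\alpha .$$

*Proof.* A bond can be broken only by an update at one of its coordinates, so (10) holds with $r=k$. Since $\lambda\le1$, we have $3+2B\le3e^B/\lambda$. Now apply Theorem 1. ∎

## 5 The Swendsen–Wang Dynamics

### 5.1 Comparison with a Sweep

**Theorem 2.** *For every Potts model (3), with $B=\max_v\sum_u\beta_{uv}$,*
$$\operatorname{gap}(P_{SW})\ge\frac{e^{-B}}{47}\,n\operatorname{gap}(P_G),\qquad\delta(P_{SW})\ge\frac{e^{-B}}{47}\,\alpha .$$
*If every $\nu_v$ takes values in $\{0,1\}$, as in zero field with any boundary condition, then also*
$$t_{mix}(P_{SW})\le\big\lceil47e^B\alpha^{-1}\log(8n\log q+4nB)\big\rceil .$$

*Proof.* Each bond depends on two spins, and recolouring $v$ breaks only edges incident to $v$. So Corollary 1 applies with $k=2$. Under the last assumption $\mu_{\min}\ge q^{-n}e^{-nB/2}$, and the mixing bound follows from (4). ∎

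A sweep may also be taken in a fixed order. Let $\Pi_v$ be conditional expectation given $X_{-v}$, and let $T=\Pi_n\cdots\Pi_1$ for any ordering of the vertices. The reversible systematic scan is $T^*T$.

**Corollary 2.** *For every ordering, $\operatorname{gap}(P_{SW})\ge e^{-B}\operatorname{gap}(T^*T)/188$.*

*Proof.* The projection inequality of Gao (2015), proved in the Supplementary Materials, states that
$$\|f\|^2-\|Tf\|^2\le4\sum_v\|f-\Pi_vf\|^2, \tag{12}$$
with norms in $L^2(\mu)$. The left side is the Dirichlet form of $T^*T$ and the right side is $4\mathcal E(f)$. Hence $\operatorname{gap}(T^*T)\le4\gamma$, and Theorem 2 applies. ∎

### 5.2 Sharpness

**Example 1: The dependence on $n$ and $B$.** Let $q=2$ and take a single edge $uv$ with coupling $B$. Set $\nu_u=(1,0)$ and $\nu_v=(1,e^B)$. Then $X_u=1$ and $X_v$ is uniform.

From $x_v=1$, the Swendsen–Wang chain drops the bond with probability $e^{-B}$, and then chooses colour $2$ with probability $e^B/(1+e^B)$. From $x_v=2$, it chooses colour $1$ with probability $1/(1+e^B)$. Its gap is therefore $2/(1+e^B)$.

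For $n/2$ disjoint copies of this edge the gap is unchanged, while $\gamma=1$ because $\mu$ is a product measure. Thus
$$\operatorname{gap}(P_{SW})\le2e^{-B}\,n\operatorname{gap}(P_G),$$
and (1) is sharp within a factor of $94$ for every $B$ and every even $n$.

**Example 2: Slowly relaxing systems.** Let $q=2$ and take the critical Ising model on the complete graph with $m$ vertices, so that all couplings equal $2/m$. Attach to each vertex two new neighbours, pinned to opposite colours, by edges of coupling $1$. This changes neither the law of the free spins nor $\gamma$, and $B\le4$. It is known that $\gamma\asymp m^{-1/2}$ (Ding et al., 2009). The magnetization $M$, the sum of the free spins coded as $\pm1$, has the classical critical variance of order $m^{3/2}$.

Condition on the spins and on the bonds between free vertices. A component of $j$ free vertices has exactly $j$ satisfied edges to pinned vertices, so it remains unattached with probability $e^{-j}$. Only unattached components are recoloured. Hence the Swendsen–Wang Dirichlet form of $M$ is
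$$\mathbb E\operatorname{Var}(M\mid\omega_1)=\mathbb E\sum_C|C|^2e^{-|C|}\le m .$$
It follows that $\operatorname{gap}(P_{SW})=O(m^{-1/2})=O(\gamma)$. The linear dependence on $\gamma$ in (1) is therefore optimal also as $\gamma\to0$.

## 6 Applications

1. **Critical slowing down.** On boxes or tori of $\mathbb Z^d$ with coupling $\beta$, we have $B\le2d\beta$. For every $q$ and every boundary condition, the Swendsen–Wang relaxation time is at most $47e^{2d\beta}$ times the Glauber relaxation time measured in sweeps. Define the dynamic exponent $z$ by a relaxation time of $L^{z+o(1)}$ at side length $L$. Whenever the exponents exist, $z_{SW}\le z_G$. Ullrich's inequality gives $z_{SW}\le z_G+d$.

2. **Transfer of log-Sobolev inequalities.** Consider the zero-field Ising model on subsets of $\mathbb Z^d$ with $d\ge5$ and $\beta<\beta_c$. Bauerschmidt and Dagallier (2024) show that $\alpha\ge c(\beta_c-\beta)^a$, with $c,a>0$ depending only on $d$. Theorem 2 then gives $t_{mix}(P_{SW})=O\{(\beta_c-\beta)^{-a}\log n\}$. For the Ising model on regular trees with plus boundary, Martinelli et al. (2004) show that $\alpha$ is bounded below uniformly in the depth, at every temperature. Theorem 2 recovers from this the $O(\log n)$ bound of Blanca et al. (2023) for that model.

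3. **Isolated-vertex dynamics.** Replace each edge $uv$ by $q$ bonds $(uv,a)$ of weight $\beta_{uv}$, where $(uv,a)$ is satisfied when $x_u=x_v=a$. The cluster chain $P_{IV}$ now recolours only the vertices that touch no kept bond. This is the parallel local chain of Blanca et al. (2019). We have
$$\frac{e^{-B}}{47}\,\gamma\le\operatorname{gap}(P_{IV})\le\gamma .$$
The lower bound is Corollary 1. For the upper bound, note that the spins are independent given $\omega_1$. The Efron–Stein inequality then gives $\mathbb E\operatorname{Var}(f\mid\omega_1)\le\sum_v\mathbb E\operatorname{Var}(f\mid\omega_1,X_{-v})\le\mathcal E(f)$.

4. **Edwards–Sokal algorithms.** Let $\mu(x)\propto\nu(x)\prod_jW_j(x)$ with $W_j>0$. The algorithm draws independent $U_j$ uniformly on $(0,W_j(x))$, and then samples from $\nu$ restricted to $\{y:W_j(y)\ge U_j\text{ for all }j\}$.

   Let $w_1<w_2<\cdots$ be the values of $W_j$. For $l\ge2$, introduce a bond $(j,l)$ of weight $\log(w_l/w_{l-1})$, satisfied when $W_j(x)\ge w_l$. Then $\mu(x)e^{-\beta(A(x))}\propto\nu(x)$. For $w_l\le W_j(x)$, no bond above level $l$ is kept with probability $w_l/W_j(x)=\mathbb P(U_j\le w_l)$. So the algorithm is the cluster chain of this bond system, and Theorem 1 applies with
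$$\beta(A(x)\setminus A(y))=\sum_j\{\log W_j(x)-\log W_j(y)\}_+ .$$
No ferromagnetic assumption is needed.

5. **Weighted permutations.** Let $\mu(\pi)\propto\prod_iW(i,\pi(i))$ with $W>0$. The construction in item 4 replaces the weights by random restrictions on the positions and samples a permitted permutation uniformly. The choice $W(i,j)=e^{-2\theta(j-i)_+}$ gives the Mallows footrule model and the hit and run algorithm of Zhong (2021), who analysed it for $\theta$ of order $1/n$.

   Fix an integer $L\ge1$. Consider the Metropolis chain that proposes, at rate $1/(2L)$, each exchange of two values at distance at most $L$, and let $\gamma_L$ be its gap. A given row takes part in proposals at total rate at most $1$, so $r=1$. Only the row whose value increases loses bonds, so $B=2\theta L$. Hence, for every $\theta>0$, the relaxation time of hit and run is at most $3+4\theta L+22e^{2\theta L}/\gamma_L$.

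## 7 Discussion

We have shown that one cluster step is worth a full sweep of local updates, up to a constant determined by the total interaction at a vertex. The only input is a Poincaré or log-Sobolev inequality for the target distribution itself. The comparison therefore remains valid at critical points, and under boundary conditions that are essential for fast mixing.

The inequality cannot be reversed in general. On the complete graph at low temperature, the Glauber dynamics for the Ising model is exponentially slow, while Swendsen–Wang mixes in $O(\log n)$ steps (Long et al., 2014).

Two questions remain open. First, our examples use fields or pinned vertices, and we do not know whether the factor $e^{-B}$ in (1) is needed when there are neither. Second, our mixing bound passes through the log-Sobolev constant, and we have not compared the two total variation mixing times directly.

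## Supplementary Materials

### A. Proofs

*Proof of Claim 2.* We use the standard semigroup argument. Let $\xi'$ be an independent copy of $\xi$, and for $0\le t\le s$ put $G_t(\omega)=\mathbb Eg(\omega\cup\xi'_{s-t})$. By (6),
$$\partial_tG_t(\omega)=-\sum_{e\in S}\beta_e\{G_t(\omega+e)-G_t(\omega)\}.$$
Let $u(t)=\mathbb E\Phi(G_t(\xi_t))$, so that $u(s)-u(0)=\operatorname{Ent}_\Phi g(\xi_s)$. A second use of (6) gives
$$u'(t)=\sum_{e\in S}\beta_e\,\mathbb E\,D\big(G_t(\xi_t+e)\mid G_t(\xi_t)\big)\le\sum_{e\in S}\beta_e\,\mathbb E\,D\big(g(\xi_s+e)\mid g(\xi_s)\big).$$
The inequality holds because $D$ is jointly convex and $\xi_t\cup\xi'_{s-t}$ has the law of $\xi_s$. Integrating over $[0,s]$ proves the claim. ∎

*Proof of (12).* We follow O'Donnell and Venkateswaran (2022). Put $Q_v=\mathrm{Id}-\Pi_v$, $g_0=f$ and $g_v=\Pi_vg_{v-1}$. By orthogonality,
$$d:=\|f\|^2-\|g_n\|^2=\sum_v\|Q_vg_{v-1}\|^2 .$$
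We also have $f-g_n=\sum_vQ_vg_{v-1}$ and $2\langle f,g_n\rangle\le\|f\|^2+\|g_n\|^2$. Hence
$$\frac d2\le\langle f,f-g_n\rangle=\sum_v\langle Q_vf,Q_vg_{v-1}\rangle\le\Big(d\sum_v\|Q_vf\|^2\Big)^{1/2},$$
which gives $d\le4\sum_v\|Q_vf\|^2$. ∎
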